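# Counters and automata on surface groups: multiple context-freeness and rational subset membership

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle two problems about closed hyperbolic surface groups. First, their word problems are not multiple context-free, which answers a question of Gilman, Kropholler and Schleimer. The proof adds a counter to a hypothetical grammar, following Ibarra and McQuillan, and obtains a semilinear set of irrational slope. Second, their rational subset and submonoid membership problems are decidable. This follows from a dichotomy for finite automata over these groups. On one side of the dichotomy counters can again be added, which gives membership algorithms in central extensions.

## 1. Introduction

For $g\ge2$ let
$$\Gamma_g=\langle a_1,b_1,\dots,a_g,b_g\mid [a_1,b_1]\cdots[a_g,b_g]\rangle .$$
The *word problem* $\mathrm{WP}(\Gamma)$ of a finitely generated group is the language of words representing $1$. A subset of $\Gamma$ is *rational* if it is the image of a regular language. The *rational subset membership problem* asks whether a given element lies in the rational subset defined by a given finite automaton. Membership in finitely generated submonoids is a special case.

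### Previous results

The word problem is multiple context-free (MCF) for $\mathbb Z^2$ [Sa] and for all $\mathbb Z^n$ [Ho]. This property is preserved by finite graphs of groups with finite edge groups [KS]. Gilman, Kropholler and Schleimer [GKS] showed that it fails for nilpotent groups that are not virtually abelian, for finite-volume hyperbolic 3-manifold groups, and for many right-angled Artin groups. They asked whether $\mathrm{WP}(\Gamma_g)$ is MCF.

Groups with MCF word problem have decidable rational subset membership [DEFL], so a positive answer would have settled a second open problem. For free groups, rational subset membership was solved by Benois in 1969 [Be]. For surface groups, membership was known to be decidable in special cases:

- finitely generated subgroups, for example by [Sc];
- prefix monoids [MMS];
- Magnus submonoids, submonoids satisfying an exponent-sum condition, and certain graded submonoids [FG];
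- rational subsets satisfying a fellow-travelling hypothesis, which was verified for certain Dehn-reduced submonoids [ABDFR].

### New results

**Theorem A.** *For every $g\ge 2$, the language $\mathrm{WP}(\Gamma_g)$ is not multiple context-free.*

Consequently, no finitely generated group containing some $\Gamma_g$ has MCF word problem.

**Theorem B.** *Let $\Gamma$ act properly and cocompactly by isometries on the hyperbolic plane. The shortlex normal forms of any rational subset of $\Gamma$ form a regular language, which can be computed from an automaton for the subset. Hence rational subset membership and submonoid membership are decidable in $\Gamma$, and the rational subsets form an effective Boolean algebra.*

This covers all closed hyperbolic surface groups, orientable or not, and all cocompact Fuchsian groups.

Call a strongly connected automaton over $\Gamma$ *full* if, at every state, the values of the closed paths form a finite-index subgroup.

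**Theorem C.** *Let $\Gamma$ be as in Theorem B, and let $E$ be a central extension of $\Gamma$ by $\mathbb Z^k$. Suppose we are given*

- *an automaton over $E$ whose image over $\Gamma$ has no full strongly connected component,*
- *a reversal-bounded counter machine reading sequences of its edges, and*
- *an element $e\in E$.*

*It is decidable whether some accepting path has value $e$ and is accepted by the counter machine. In particular, membership is decidable in every finitely generated submonoid of $E$ whose image in $\Gamma$ is not a finite-index subgroup.*

### Method

A *full trio* is a language family closed under homomorphism, inverse homomorphism and intersection with regular languages. It is *semilinear* if all its languages have semilinear Parikh image. Let NCM denote the languages of one-way nondeterministic reversal-bounded counter machines.

**Counter principle** (Ibarra and McQuillan [IM, Proposition 1]). *If $L$ belongs to a semilinear full trio and $N\in\mathrm{NCM}$, then every homomorphic image of $L\cap N$ is semilinear.*

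Their idea is to write counter operations as extra letters and do the counting on the Parikh image. It therefore applies to grammars as well as machines. In Theorems A and C we use such counters to record the coordinate of a central extension. Theorems B and C also need a geometric ingredient, proved in Section 3.

## 2. Proof of Theorem A

Let $\Sigma$ consist of the standard generators of $\Gamma_g$ and their inverses. Let $W\subseteq\Sigma^*$ be the word problem and $R$ the defining relator.

### 2.1 Signed area

The Cayley complex is a tiling of the plane by $4g$-gons, with $4g$ at each vertex. Orient each cell by $R$. Each generator occurs in $R$ once with each sign, so each edge has opposite signs in its two cells.

A word $w\in W$ labels a loop at $1$. This loop bounds a unique finitely supported integer 2-chain $\phi_w$. Put $\operatorname{area}(w)=\sum_f\phi_w(f)$. If $w$ is freely equal to a product of conjugates of $R^{\pm1}$, its area is the sum of the exponents.

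We use a theorem of Häggström, Jonasson and Lyons [HJL]. In the graph of the regular hyperbolic tiling with vertex degree $d$ and face degree $d'$,
$$\inf_{\Phi}\frac{|\partial\Phi|}{|\Phi|}=(d-2)\sqrt{1-\frac4{(d-2)(d'-2)}}.$$
Here $\Phi$ ranges over nonempty finite vertex sets and $\partial\Phi$ is the edge boundary. For the dual of our tiling $d=d'=4g$, and the infimum is
$$\iota=4\sqrt{g(g-1)}.$$
This is irrational, because $(g-1)^2<g(g-1)<g^2$.

**Lemma 1.** *The supremum of $\operatorname{area}(w)/|w|$ over nonempty $w\in W$ is $1/\iota$.*

*Proof.* Let $\Phi_j=\{f:|\phi_w(f)|\ge j\}$. Summing over pairs of adjacent cells gives
$$|w|\ge\sum_{\{f,f'\}}|\phi_w(f)-\phi_w(f')|\ge\sum_{j\ge1}|\partial\Phi_j|\ge\iota\sum_{j\ge1}|\Phi_j|\ge\iota\operatorname{area}(w).$$
Conversely, let $\Phi$ be a nonempty finite set of cells. Its boundary cycle is a sum of closed edge paths of total length $|\partial\Phi|$. Concatenating their labels gives a word in $W$ of length $|\partial\Phi|$ and area $|\Phi|$. ∎

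Embed $\Gamma_g$ as a cocompact lattice in $G=\mathrm{PSL}_2(\mathbb R)$. The universal cover $\widetilde G\to G$ has central infinite cyclic kernel $\langle\zeta\rangle$. Lift the generators to $\widetilde G$, sending inverse letters to inverse elements, and write $\tilde w$ for the resulting lift of a word $w$.

A Fuchsian representation has Euler number $\pm(2g-2)$; see [Go]. Thus $\tilde R=\zeta^{2g-2}$ for a suitable choice of the generator $\zeta$. For $w\in W$ we get
$$\tilde w=\zeta^{n(w)},\qquad\text{where } n(w)=(2g-2)\operatorname{area}(w).\tag{1}$$

### 2.2 Adding a counter to a grammar

An MCF grammar has finitely many nonterminals $A$, each deriving tuples of words of a fixed dimension $d(A)$. The start symbol $S$ has dimension one. There are finitely many rules $A\to f(B_1,\dots,B_m)$, with $m\ge0$. The function $f$ builds a tuple by concatenating letters and components of its arguments, using each component at most once.

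We may assume that each component is used exactly once [SMFK], and that every nonterminal occurs in some complete derivation. MCF languages form a semilinear full trio that is closed under concatenation [SMFK, VWJ].

**Lemma 2.** *Suppose $W$ is MCF. Then there is an MCF language $L$ over $\Sigma\cup\{\oplus,\ominus\}$ such that erasing $\oplus,\ominus$ maps $L$ onto $W$, and*
$$|u|_\oplus-|u|_\ominus=n(w)$$
*whenever $u\in L$ has image $w$.*

*Proof.* Fix a grammar for $W$. Let $T_A$ be the set of tuples derivable from $A$.

A *context* for $A$ is the word obtained from a complete derivation by replacing one subderivation of $A$ with variables $x_1,\dots,x_{d(A)}$. Each variable occurs exactly once in a context $c$, and $c(t)\in W$ for all $t\in T_A$.

For $t,t'\in T_A$, write $t\sim t'$ if $n(c(t))-n(c(t'))$ is the same for all contexts $c$ for $A$. Denote this common value by $\Delta(t,t')$. The relation $\sim$ is an equivalence, and $\Delta(t,t'')=\Delta(t,t')+\Delta(t',t'')$ within a class.

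*Step 1: there are finitely many classes.* Let $V_A\subseteq G^{d(A)}$ be the set of tuples at which every context for $A$ evaluates to $1$. Its preimage in $\mathrm{SL}_2(\mathbb R)^{d(A)}$ is defined by the conditions $c(x)=\pm I$, each of which is real algebraic. By Hilbert's basis theorem, the preimage is a real algebraic set. It therefore has finitely many path components [BCR, Chapter 2], and so does $V_A$.

Every $t\in T_A$ evaluates to a point of $V_A$. Suppose the values of $t$ and $t'$ are joined by a path in $V_A$. Lift this path to $\widetilde G^{d(A)}$, starting at $(\tilde t_j)_j$. It ends at $(\tilde t'_j\zeta^{k_j})_j$ for some integers $k_j$.

Evaluate any context $c$ along the lifted path. The value varies continuously and lies in the discrete group $\langle\zeta\rangle$, so it is constant. Each variable occurs once in $c$, so
$$n(c(t))=n(c(t'))+\sum_jk_j .$$
The integers $k_j$ do not depend on $c$. Hence $t\sim t'$, which proves Step 1.

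*Step 2: the classes respect the rules.* Consider a rule $A\to f(B_1,\dots,B_m)$. Substituting $f$ into a context for $A$, and fixing derivable tuples in all arguments except the $j$th, gives a context for $B_j$. So if $t^j\sim s^j$ in $T_{B_j}$ for all $j$, changing one argument at a time gives
$$f(t^1,\dots,t^m)\sim f(s^1,\dots,s^m),$$
with difference $\sum_j\Delta(t^j,s^j)$.

Choose a representative of each class. Write $\hat t$ for the representative of $t$, and put $\nu(t)=\Delta(t,\hat t)$. Then
$$\nu\big(f(t^1,\dots,t^m)\big)=\sum_j\nu(t^j)+\nu\big(f(\hat t^1,\dots,\hat t^m)\big).\tag{2}$$
The last term depends only on the rule and the classes of the arguments.

*Step 3: the new grammar.* Its nonterminals are the pairs consisting of an old nonterminal $A$ and a class in $T_A$. For every old rule and every choice of classes for its arguments, include the corresponding rule. The class on its left side is determined by Step 2.

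Let $k$ be the last term of (2). The new rule also appends $\oplus^k$ to its first component, or $\ominus^{-k}$ if $k<0$. By induction, $(A,\text{class})$ derives marked versions of exactly the tuples $t$ in that class, and the number of $\oplus$ minus the number of $\ominus$ is always $\nu(t)$.

Since $x_1$ is a context for $S$, we have $n(w)=\nu(w)+n(\hat w)$ for $w\in W$. Add a new start symbol with one rule for each class in $T_S$, appending markers of total value $n(\hat w)$. ∎

### 2.3 The contradiction

Suppose $W$ is MCF. Take $L$ from Lemma 2 and a new letter $y$. Intersect the MCF language $Ly^*$ with the NCM language defined by $|u|_\oplus=|u|_\ominus+|u|_y$, and erase $\oplus,\ominus$. By the counter principle,
$$\{\,w\,y^{n(w)}: w\in W,\ n(w)\ge0\,\}\tag{3}$$
is semilinear. So $P=\{(|w|,n(w)):w\in W,\ n(w)\ge0\}$ is a finite union of linear sets.

By Lemma 1 and (1), the supremum of $m/\ell$ over nonzero $(\ell,m)\in P$ is the irrational number $(2g-2)/\iota$. Because it is finite, no constant or period of the linear sets has the form $(0,m)$ with $m>0$. The supremum therefore equals the largest slope among the finitely many nonzero constants and periods. That slope is rational, a contradiction. Theorem A follows. ∎

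## 3. A dichotomy for automata

From now on $\Gamma$ acts properly and cocompactly by isometries on the hyperbolic plane $\mathbb H$, and $\Sigma$ is a finite symmetric generating set. Fix $o\in\mathbb H$ and put $\lambda=\max_{s\in\Sigma}d(o,so)$.

An *automaton* $X$ is a finite directed graph with state set $Q$ and edge labels in $\Sigma\cup\{1\}$. The *value* of a path is the product of its labels. Let $M_q$ be the monoid of values of closed paths at $q$.

The *cover* of $X$ has vertex set $\Gamma\times Q$. It has an edge $(\gamma,p)\to(\gamma s,q)$ for each $\gamma\in\Gamma$ and each edge $p\xrightarrow{s}q$ of $X$. A *walk* is a finite directed path in the cover, possibly of length zero.

Draw $(\gamma,q)$ at $\gamma o$, and draw edges as geodesic segments. These have length at most $\lambda$. The resulting image of a walk is its *trace*. Traces can cross without the walks having a common vertex.

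Call $X$ *thin* if there is a constant $D$ such that, for every walk, the geodesic segment joining its ends lies in the $D$-neighbourhood of its trace. This is a directed version of Manning's bottleneck property [Ma].

**Theorem 3.** *Every strongly connected automaton over $\Gamma$ is full or thin.*

For a vertex $v$, let $R^+(v)$ be the union of the traces of walks starting at $v$. Let $R^-(v)$ be the corresponding union for walks ending at $v$. These are closed, path-connected, locally finite unions of segments. If there is a walk from $u$ to $v$, then $R^+(v)\subseteq R^+(u)$.

Let $\Lambda^\pm(v)$ be the set of accumulation points of $R^\pm(v)$ in $\partial\mathbb H$. These are analogues of the forward and backward limit sets that Jacques and Short [JS] use to detect when a Möbius semigroup is a group.

We use planarity through the following standard *crossing fact*. If $\xi_1,\dots,\xi_4$ are distinct boundary points of a closed disc in cyclic order, then every path in the disc from $\xi_1$ to $\xi_3$ meets every path from $\xi_2$ to $\xi_4$.

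### 3.1 Two lemmas

For $\rho>0$, define $F_\rho\subseteq\partial\mathbb H$ as follows. A point $\xi$ belongs to $F_\rho$ if, for some state $q$ and some sign $\epsilon$,

- $\xi\in\Lambda^\epsilon(1,q)$, and
- some path $[0,\infty)\to\mathbb H\setminus R^\epsilon(1,q)$ starts in the closed ball $B(o,\rho)$ and converges to $\xi$.

**Lemma 4.** *The set $F_\rho$ is finite.*

*Proof.* Fix $R=R^\epsilon(1,q)$. Only finitely many segments of $R$ meet $B(o,\rho)$, so only finitely many components of $\mathbb H\setminus R$ meet that ball. It suffices to show that each component $U$ contributes at most three points.

Suppose $U$ contributes $\xi_1,\dots,\xi_4$, in cyclic order. Then there is a path from $\xi_1$ to $\xi_3$ whose interior lies in $U$. Its image is compact in the closed disc, so it misses path-connected neighbourhoods of $\xi_2$ and $\xi_4$. Both neighbourhoods meet $R$. Since $R$ is path-connected, we obtain a path from $\xi_2$ to $\xi_4$ disjoint from the first. This contradicts the crossing fact. ∎

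**Lemma 5.** *For every finite $F\subseteq\partial\mathbb H$ there is a $\Gamma$-invariant, locally finite family $\mathcal L$ of geodesic lines such that:*

1. *no member of $\mathcal L$ has an endpoint in $F$;*
2. *for every line $Y$ and every $z\in Y$, some member of $\mathcal L$ crosses $Y$ within distance $1$ of $z$, at an angle in $[\pi/4,\pi/2]$.*

*Proof.* We use three classical facts about cocompact Fuchsian groups. Axes of hyperbolic elements are dense in the space of lines. The orbit of an axis is locally finite. Two axes with a common endpoint coincide.

It follows that the axes with an endpoint in $\Gamma F$ form finitely many orbits, hence a locally finite family. The remaining axes are still dense.

For each pair $(Y,z)$, choose a remaining axis crossing $Y$ at distance less than $1$ from $z$ and at an angle greater than $\pi/4$. The same axis works for all nearby pairs. The space of pairs is compact modulo $\Gamma$, so finitely many orbits of axes suffice. ∎

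### 3.2 Proof of Theorem 3 when some $\Lambda^+(v)$ is the whole circle

Every vertex has a walk to a translate of $v$, so $\Lambda^+(u)=\partial\mathbb H$ for all $u$. We show that $X$ is full.

We first claim that $d(z,R^+(u))$ is bounded, uniformly in $z\in\mathbb H$ and $u$. Suppose instead that $d(z_n,R^+(u_n))\to\infty$. Take $\mathcal L$ from Lemma 5 with $F=F_{\lambda+1}$. After moving $z_n$ by at most $1$, we may assume that it lies on a line $L_n\in\mathcal L$.

The set $R^+(u_n)$ is connected and accumulates on both sides of $L_n$, so it meets $L_n$. Let $y_n$ be an intersection point nearest to $z_n$. Choose a vertex $x_n$ reachable from $u_n$ and drawn within $\lambda$ of $y_n$. Then $R^+(x_n)$ misses the segment $(y_n,z_n]$, whose length tends to infinity.

Translate each configuration by an element of $\Gamma$ so that $x_n=(1,q_n)$. By local finiteness of $\mathcal L$, we can pass to a subsequence on which $q_n=q$ and $L_n=L$ are constant, $y_n\to y$, and $z_n$ tends to an endpoint $\xi$ of $L$.

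The open ray from $y$ to $\xi$ misses $R^+(1,q)$. Moreover $d(o,y)\le\lambda$ and $\xi\in\Lambda^+(1,q)$. So $\xi\in F_{\lambda+1}$, contrary to the choice of $\mathcal L$. This proves the claim.

Now fix any state $q$. From every vertex we can walk to within a bounded distance of $o$, and then reach state $q$ in fewer than $|Q|$ further steps. Hence there is a finite set $\Phi\subseteq\Gamma$ that meets $\gamma M_q$ for every $\gamma\in\Gamma$.

Given $h\in M_q$, choose $f_0\in\Phi$ and then successively $f_{j+1}\in\Phi\cap f_jhM_q$. Two terms of this sequence coincide, which gives $1\in hM_q$. Thus $M_q$ is a group. Each of its left cosets meets $\Phi$, so it has finite index.

### 3.3 Proof of Theorem 3 when no $\Lambda^+(v)$ is the whole circle

We show that $X$ is thin. The idea is that points of $R^-(x)$ supply obstacles to walks leaving $x$, and two such obstacles can be joined into a barrier.

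**Obstacles.** For every vertex $v$, some closed half-plane misses $R^+(v)$. There are finitely many orbits of vertices, so these half-planes can be chosen at uniformly bounded distance from $v$.

Every point of $R^-(x)$ lies within $\lambda$ of a vertex $v$ with $R^+(x)\subseteq R^+(v)$. Hence there is a constant $\kappa>0$ such that:

> **(O)** For every vertex $x$ and every point $p\in R^-(x)$, some closed half-plane $P$ satisfies $d(p,P)\le\kappa$ and $P\cap R^+(x)=\varnothing$.

Put $A=3e^\kappa$. In the upper half-plane model we have:

> **(E)** If $P$ is a closed half-plane with $d(p,P)\le\kappa$, then there is a path from $p$ to a point of $\mathbb R$ that stays within Euclidean distance $A\operatorname{Im}p$ of $p$. Apart from its last point, it lies in $B(p,\kappa)\cup P$.

To see this, follow a geodesic from $p$ to a point $p'\in P\cap B(p,\kappa)$. This segment stays within Euclidean distance $(e^\kappa-1)\operatorname{Im}p$ of $p$. At least one of the two geodesic rays leaving $p'$ horizontally stays in $P$. That ray is a quarter circle, and it stays within Euclidean distance $\sqrt2\operatorname{Im}p'\le\sqrt2e^\kappa\operatorname{Im}p$ of $p'$.

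**Constants.** Define
$$s=d\big(2A+i,\ i|2A+i|\big),\qquad r=s+\kappa+1,\qquad t_0=e^{r+\lambda},$$
$$\rho=r+\lambda+d\big(i,\ t_0(2A+i)\big).$$
These numbers depend only on $\kappa$ and $\lambda$. Now take $\mathcal L$ from Lemma 5 with $F=F_\rho$.

**A limiting configuration.** Suppose $X$ is not thin. Then there are walks $\alpha_n$, drawn from $a_n$ to $b_n$, and points $z_n\in[a_n,b_n]$ whose distance from the trace of $\alpha_n$ tends to infinity. After moving $z_n$ by at most $1$, we may assume that a line $L_n\in\mathcal L$ crosses $[a_n,b_n]$ at $z_n$ at an angle of at least $\pi/4$.

The line $L_n$ separates $a_n$ from $b_n$, so it meets the trace. Among the points of $L_n$ within distance $r$ of the trace, let $y_n$ be one nearest to $z_n$. Then $d(y_n,z_n)\to\infty$, and for large $n$,
$$\text{the trace of $\alpha_n$ has distance at least $r$ from }[y_n,z_n].\tag{4}$$

Choose a vertex of $\alpha_n$ within $r+\lambda$ of $y_n$. Translating and passing to a subsequence as before, we may assume that:

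- this vertex is a fixed vertex $x=(1,q)$;
- $L_n=L$ is a fixed line;
- $y_n\to y$, and $z_n$ tends to an endpoint $\xi$ of $L$.

Choose upper half-plane coordinates with $y=i$ and $\xi=\infty$. Then $L$ is the imaginary axis. Since $d(o,i)\le r+\lambda$, we have $|o|\le t_0$.

Write $z_n=iT_n$. The line through $a_n$ and $b_n$ crosses $L$ at $iT_n$ at an angle of at least $\pi/4$. All its points therefore have modulus at least $T_n\tan(\pi/8)$. So $|a_n|\to\infty$ and $|b_n|\to\infty$. Since $a_n\in R^-(x)$, we get $\xi\in\Lambda^-(x)$.

**The barrier.** The two Euclidean rays $\{t(\pm2A+i):t\ge t_0\}$ start in $B(o,\rho)$ and converge to $\xi$. Since $\xi\in\Lambda^-(x)$ but $\xi\notin F_\rho$, both rays meet $R^-(x)$. Choose intersection points $p_\pm=t_\pm(\pm2A+i)$.

By (O), there are half-planes $P_\pm$ within distance $\kappa$ of $p_\pm$ that miss $R^+(x)$. By (E), there are corresponding paths $\eta_\pm$ from $p_\pm$ to $\mathbb R$. Along $\eta_+$ the real part is at least $At_0$, and along $\eta_-$ it is at most $-At_0$.

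Let $J$ be the segment of $L$ between $i|p_-|$ and $i|p_+|$. Form a path $\Theta$ by following $\eta_-$ backwards, then $[p_-,i|p_-|]$, then $J$, then $[i|p_+|,p_+]$, and finally $\eta_+$. It has three properties:

1. It joins a negative real point to a positive real point.
2. It lies in $\{w:At_0\le|w|\le T\}$ for some finite $T$.
3. Each of its points in $\mathbb H$ lies in $P_-\cup P_+$ or within distance $s+\kappa<r$ of $J$.

Take $n$ so large that (4) holds, $J\subseteq[y_n,z_n]$, and $|b_n|>T$. The part of $\alpha_n$ from $x$ onwards has trace in $R^+(x)$, so it misses $P_\pm$. By (4) and property 3, it misses $\Theta$.

Extend this trace by the Euclidean segment from $0$ to $o$ and the radial ray from $b_n$ to $\infty$. By property 2, both extensions miss $\Theta$. We obtain a path from $0$ to $\infty$ disjoint from $\Theta$. By property 1, this contradicts the crossing fact. Theorem 3 is proved. ∎

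**Corollary 6.** *An automaton with no full strongly connected component is thin.*

*Proof.* A walk is a concatenation of at most $|Q|$ walks within components and fewer than $|Q|$ single edges. Each component is thin by Theorem 3. In a hyperbolic geodesic polygon with at most $2|Q|$ sides, each side lies within a bounded distance of the union of the others. ∎

## 4. Proof of Theorem B

From now on, distances are word distances in $\Gamma$. For vertices of the cover, they are measured between first coordinates. Choose an integer $\delta$ such that, in every geodesic triangle of the Cayley graph, each vertex on a side is within $\delta$ of a vertex on another side.

Let $s_1\cdots s_n$ be a word, and put $\gamma_j=s_1\cdots s_j$. A walk from $(1,p)$ *$K$-follows* this word if it visits vertices $u_0=(1,p),u_1,\dots,u_n$ in this order, with repetitions allowed, such that $d(u_j,\gamma_j)\le K$ for all $j$.

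**Lemma 7.** *For every automaton $X$ there is a constant $K_0$ with the following properties. Let $\alpha$ be a walk from $(1,p)$ to $(\gamma,q)$, and let $w$ be a geodesic word for $\gamma$.*

*(a) If $\alpha$ visits no full component, then $\alpha$ $K_0$-follows $w$.*

*(b) In all cases, some walk with the same ends as $\alpha$ $K_0$-follows $w$.*

*Proof.* (a) Delete the full components. The remaining automaton is thin by Corollary 6. The orbit map $\Gamma\to\mathbb H$ is a quasi-isometry, so the Morse lemma gives an integer $D$ with this property: for every walk of the remaining automaton, every vertex of a Cayley geodesic joining its ends is within $D$ of a vertex of the walk.

Put $N=D+2\delta+1$. Suppose $\alpha$ visits a vertex $u$ within $D+\delta$ of $\gamma_j$, where $j+N\le n$. Consider a geodesic triangle with corners $\gamma_j,u,\gamma_n$ and one side along $w$.

The point $\gamma_{j+N}$ is more than $\delta$ from the side $[\gamma_j,u]$. It is therefore within $\delta$ of the side $[u,\gamma_n]$. Hence it is within $D+\delta$ of a vertex visited by $\alpha$ from $u$ onwards.

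This constructs $u_0,u_N,u_{2N},\dots$ in order. Put $u_j=u_{N\lfloor j/N\rfloor}$ for the other indices. Any $K_0\ge D+\delta+N$ works.

(b) By (a), we may assume that $\alpha$ visits a vertex $(h,q')$ with $q'$ in a full component. Any two vertices of $hM_{q'}\times\{q'\}$ are joined by a walk. Since $M_{q'}$ has finite index, each $\gamma_j$ is within a bounded distance of such a vertex $u_j$, with a bound independent of $h$. Insert at $(h,q')$ a closed walk visiting $u_1,\dots,u_n$ in order. ∎

Part (b) is essentially the condition called weak proximacy in [ABDFR], where it is a hypothesis. To turn it into an algorithm we use a completion test, in the spirit of [KMW, ABDFR].

Call a subset of $\Gamma$ *regular* if its shortlex normal forms form a regular language. Call a subset of $\Gamma\times Q$ regular if each slice is regular. Hyperbolic groups are shortlex automatic [E+]. Hence regular subsets include all finite sets and are effectively closed under Boolean operations and right multiplication by generators. Inclusion between them is decidable.

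Fix an initial state $p$, and let $I$ be the set of vertices reachable from $(1,p)$. For $K\ge1$, construct a finite word automaton $\mathcal N_K$ as follows.

- Its states are the pairs $(h,q)$ with $|h|\le K$. The initial state is $(1,p)$.
- There is an $s$-transition from $(h,q)$ to $(h',q')$ if some walk of length at most $K$ leads from $(h,q)$ to $(sh',q')$.
- A state $(h,q)$ is *$q'$-accepting* if some walk of length at most $K$ leads from $(h,q)$ to $(1,q')$.

Let $I_K$ be the set of pairs $(\gamma,q)$ such that $\mathcal N_K$ $q$-accepts the normal form of $\gamma$. This is a computable regular set containing $(1,p)$. Translating and concatenating the walks that witness a run shows that $I_K\subseteq I$.

We claim that $I_K=I$ for large $K$. Consider the states with $|h|\le K_0$. Only finitely many transitions and acceptance conditions are possible among them. For large $K$, each one that is witnessed by a walk of any length is witnessed by a walk of length at most $K$. If $(\gamma,q)\in I$, apply Lemma 7(b) to the normal form of $\gamma$. The states $\gamma_j^{-1}u_j$ then form a $q$-accepting run. This proves the claim.

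**The algorithm.** For $K=1,2,\dots$, compute $I_K$ and test whether it is closed under following edges of the cover. This requires one decidable inclusion for each edge of $X$. Stop when the test succeeds.

By the claim, the algorithm stops. When it does, $I_K$ contains $(1,p)$ and is closed under edges, so $I_K=I$.

Every rational subset is a union of slices of such a set $I$, so it is effectively regular. Conversely, regular subsets are rational. All assertions of Theorem B follow. ∎

The proof also shows that each $(\gamma,q)\in I$ is reached by a walk of length at most $K(|\gamma|+1)$. Thus *every finitely generated submonoid of $\Gamma$ is undistorted*.

## 5. Proof of Theorem C

Choose generators of $E$ that map into $\Sigma\cup\{1\}$. Let $X$ be the image of the given automaton over $\Gamma$, and let $\bar e$ be the image of $e$. We build a context-free grammar by triangulating walks, as in Muller and Schupp [MS], and then add counters.

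Consider the following property.

> **S($m$).** Every walk of length at least two whose ends are at distance at most $m$ has an interior vertex within distance $m$ of both ends.

**Step 1: S($m$) holds for large $m$.** Take $D$ as in the proof of Lemma 7(a), and let $m\ge2D+3$. If the ends are at distance less than $m$, use the second vertex of the walk. If they are at distance exactly $m$, use a vertex within $D$ of a middle vertex of a geodesic joining them. Its distance from each end is positive and at most $m$.

**Step 2: reachability avoiding a finite set is regular.** Let $\Phi$ be a finite set of vertices. Let $J$ be the set of endpoints of nonempty walks from $(1,p)$ whose vertices after the first all avoid $\Phi$. We show that $J$ is regular.

Take $K$ as large as in the proof of the claim in Section 4. Choose $j>2K$ so that $\Phi$ contains no vertex at distance at least $j-2K$ from $1$. Consider a normal form $w=w'w''$ with $|w'|=j$. Then $(w,q)\in J$ if and only if $\mathcal N_K$ has a state $(h,q')$ such that

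- $(w'h,q')\in J$, and
- $\mathcal N_K$, started at $(h,q')$, $q$-accepts $w''$.

The forward implication follows from Lemma 7(a), using the vertex $u_j$. For the converse, the walks witnessing the run stay within $2K$ of prefixes of $w$ of length at least $j$, so they avoid $\Phi$.

There are finitely many prefixes $w'$ and finitely many shorter normal forms. Hence $J$ is regular.

**Step 3: a valid $m$ can be computed.** Fix states $p,q$ and an element $\gamma$ with $|\gamma|\le m$. Let $\Phi$ be the set of vertices within $m$ of both $1$ and $\gamma$. By Step 2, S($m$) holds for walks from $(1,p)$ to $(\gamma,q)$ if and only if there is a regular set that

- contains every successor of $(1,p)$ outside $\Phi$,
- is closed under edges ending outside $\Phi$, and
- contains no predecessor of $(\gamma,q)$.

These conditions are decidable for a given regular set. Enumerate integers $m\ge\max(1,|\bar e|)$ together with candidate regular sets for all triples $(p,\gamma,q)$. By Step 1, we eventually certify S($m$) for some $m$.

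**Step 4: a grammar with counters.** Take nonterminals $[p,\gamma,q]$ for $|\gamma|\le m$. Include the rule $[p,\gamma,q]\to x$ for every edge $x$ from $p$ to $q$ with value $\gamma$ in $\Gamma$. Also include all rules
$$[p,\gamma\gamma',q]\to[p,\gamma,q']\,[q',\gamma',q]$$
among these nonterminals. By S($m$) and induction on length, $[p,\gamma,q]$ generates exactly the nonempty paths from $p$ to $q$ with value $\gamma$.

Fix a computable section $\sigma:\Gamma\to E$ by lifting normal forms. Give an edge rule the weight $e_x\sigma(\gamma)^{-1}\in\mathbb Z^k$, where $e_x$ is the label of $x$ in $E$. Give a binary rule the weight $\sigma(\gamma)\sigma(\gamma')\sigma(\gamma\gamma')^{-1}\in\mathbb Z^k$. These vectors can be computed by enumerating consequences of a finite presentation of $E$.

Since $\mathbb Z^k$ is central, a path derived from $[p,\gamma,q]$ has value $\sigma(\gamma)$ times the total weight of its derivation.

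Let each rule emit letters $\oplus_j,\ominus_j$, for $1\le j\le k$, that spell its weight. Start from the nonterminals $[p,\bar e,q]$ with $p$ initial and $q$ accepting. Now impose two conditions: the total weight equals $e\,\sigma(\bar e)^{-1}$, and the given counter machine accepts the sequence of edge letters. Together they define an NCM language.

By the counter principle, its intersection with our context-free language is semilinear. For context-free languages this is effective [Ib, IM], so emptiness is decidable. The empty path is checked separately.

Finally, a finitely generated submonoid is the monoid of values of closed paths at the base state of a bouquet of cycles. This automaton is strongly connected. It is not full if the image of the submonoid in $\Gamma$ is not a finite-index subgroup. ∎

**Remark.** Semilinearity can fail when full components are allowed. Let $E$ be the preimage of $\Gamma_g$ in $\widetilde G$, and let $y$ represent $\zeta^{-1}$. Then $\mathrm{WP}(E)\cap\Sigma^*y^*$ is the language (3), and the slope argument of Section 2.3 shows that it is not semilinear. We do not know whether the decidability in Theorem C extends to full components. We also do not know whether $\mathrm{WP}(\Gamma_g)$ itself lies in some semilinear full trio.

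## References

[ABDFR] L. Asencio-Martín, J. R. Britnell, A. Duncan, D. Francoeur, S. Rees, *Stallings foldings for rational subsets of automatic groups*, arXiv:2607.26284.

[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[Be] M. Benois, *Parties rationnelles du groupe libre*, C. R. Acad. Sci. Paris 269 (1969).

[DEFL] A. Duncan, M. Elder, L. Frenkel, M. Lyu, *A substitution lemma for multiple context-free languages*, arXiv:2509.02117.

[E+] D. B. A. Epstein et al., *Word Processing in Groups*, Jones and Bartlett, 1992.

[FG] I. Foniqi, R. D. Gray, *Magnus submonoids and membership problems in one-relator, surface and hyperbolic groups*, arXiv:2509.24480.

[GKS] R. H. Gilman, R. P. Kropholler, S. Schleimer, *Groups whose word problems are not semilinear*, arXiv:1804.09609.

[Go] W. M. Goldman, *Topological components of spaces of representations*, Invent. Math. 93 (1988).

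[HJL] O. Häggström, J. Jonasson, R. Lyons, *Explicit isoperimetric constants and phase transitions in the random-cluster model*, Ann. Probab. 30 (2002), 443–473.

[Ho] M.-C. Ho, *The word problem of $\mathbb Z^n$ is a multiple context-free language*, arXiv:1702.02926.

[Ib] O. H. Ibarra, *Reversal-bounded multicounter machines and their decision problems*, J. ACM 25 (1978).

[IM] O. H. Ibarra, I. McQuillan, *Semilinearity of families of languages*, Int. J. Found. Comput. Sci. 31 (2020), 1179–1198.

[JS] M. Jacques, I. Short, *Semigroups of isometries of the hyperbolic plane*, Int. Math. Res. Not. (2022).

[KMW] O. Kharlampovich, A. Miasnikov, P. Weil, *Stallings graphs for quasi-convex subgroups*, J. Algebra 488 (2017).

[KS] R. P. Kropholler, D. Spriano, *Closure properties in the class of multiple context-free groups*, arXiv:1709.02478.

[Ma] J. F. Manning, *Geometry of pseudocharacters*, Geom. Topol. 9 (2005).

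[MMS] S. Margolis, J. Meakin, Z. Šuniḱ, *Distortion functions and the membership problem for submonoids of groups and monoids*, Contemp. Math. 372 (2005).

[MS] D. E. Muller, P. E. Schupp, *Groups, the theory of ends, and context-free languages*, J. Comput. System Sci. 26 (1983).

[Sa] S. Salvati, *MIX is a 2-MCFL and the word problem in $\mathbb Z^2$ is captured by the IO and the OI hierarchies*, J. Comput. System Sci. 81 (2015).

[Sc] P. Scott, *Subgroups of surface groups are almost geometric*, J. London Math. Soc. 17 (1978).

[SMFK] H. Seki, T. Matsumura, M. Fujii, T. Kasami, *On multiple context-free grammars*, Theoret. Comput. Sci. 88 (1991).

[VWJ] K. Vijay-Shanker, D. J. Weir, A. K. Joshi, *Characterizing structural descriptions produced by various grammatical formalisms*, Proc. ACL, 1987.
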